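\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Log}{Log}

\title{The $R$-Matrix in Chern-Simons Theory\\ for an Arbitrary Manin Triple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Wilson lines in perturbative Chern-Simons theory on $\R^2\times[-1,1]$, with boundary conditions given by any finite-dimensional Manin triple. After an explicit renormalisation of the coupling to the lines, crossing lines solve the quantum Yang-Baxter equation to all orders, and merging lines give the coproduct of a quasi-triangular Hopf algebra. For a simple Lie algebra we obtain the Drinfeld-Jimbo double and its universal $R$-matrix. The same integrals quantise Lie bialgebras of any dimension, without associators or traces. The main step is a vanishing theorem that requires only axial symmetry of the propagator.
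\end{abstract}

\tableofcontents

\section{Introduction}
The Feynman integrals of Chern-Simons theory are integrals of closed forms over compactified configuration spaces \cite{AS,K1,BT}. By Stokes' theorem, their topological invariance is decided on the boundary faces where vertices collide. The usual argument for discarding faces with three or more colliding vertices needs a propagator that is odd under the antipodal map. The boundary conditions that produce $R$-matrices destroy this symmetry.

These boundary conditions are given by a Manin triple $(\g,\fa,\fa^*)$. Following Costello, Witten and Yamazaki \cite{CWY}, Aamand \cite{Aa1} obtained the classical $r$-matrix from crossing Wilson lines. Aamand and Kaufman \cite{AK} obtained the first-order term of the Drinfeld-Jimbo coproduct from merging lines, and conjectured agreement to all orders. In \cite{Aa2} Aamand proved the Yang-Baxter equation to all orders when $\fa^*$ is abelian. That is the case of BF theory, where only trees occur, and where the $R$-matrix turns out to be $e^{\hbar r}$ (remark \ref{rmk:BF}).

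In this paper we treat all Manin triples, so graphs of every loop order appear. We use the propagator of \cite{AK}, which is invariant under rotations about the vertical axis. Write $U=\cU(\g)[[\hbar]]$.

\begin{theorem}\label{thm:1}
For every finite-dimensional Manin triple there are linear maps $\rho^\varphi:\g\to U$, $\varphi\in\R$, determined by Feynman integrals and equal to the inclusion modulo $\hbar$, with the following property. If the gauge field couples to each line of direction $\varphi$ through $\rho^\varphi$, then expectation values are constant in families of admissible arrangements of lines. The expectation value $R=1+\hbar r+O(\hbar^2)$ of a crossing satisfies
$$R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}.$$
\end{theorem}

\begin{theorem}\label{thm:2}
Merging two parallel lines defines a coproduct $\Delta$ on $U$, and $(U,\Delta,R)$ is a quasi-triangular Hopf algebra quantising $(\g,r)$. For the standard triple of a complex simple Lie algebra it is isomorphic to the Drinfeld-Jimbo double with its universal $R$-matrix, with no reparametrisation of $\hbar$.
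\end{theorem}

This proves the conjecture of \cite{AK} for the renormalised lines.

\begin{theorem}\label{thm:3}
Let $\fa$ be a real or complex Lie bialgebra of any dimension. The relations $\cA$ and the coproduct $*$ of definition \ref{def:local} present a quantisation of $\fa$, functorially in $\fa$. Both are sums over graphs without oriented cycles, weighted by convergent integrals.
\end{theorem}

The existence of quantisations is due to Etingof and Kazhdan \cite{EK}, whose proof uses an associator. The closest result to theorem \ref{thm:3} is the integral formula of Merkulov and Willwacher \cite{MW}. They first deform the Lie bialgebra to a ``quantizable'' one, in order to compensate for bulk collision faces. That step uses oriented cycles, that is traces, and so needs finite dimension. We show that the bulk faces vanish for an axially symmetric propagator, so that our construction has no such step.

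Quantum groups have also been related to this field theory by other methods. Dimofte and Niu \cite{DN} give a topological argument that transverse boundary conditions yield Hopf algebras. Zeng \cite{Ze} uses Koszul duality for boundary algebras and evaluates the crossing at leading order. Costello, Francis and Gwilliam \cite{CFG} use deformation theory to match quantisations of the theory, for semisimple $\g$, with quasi-Hopf algebras up to twist. Theorems \ref{thm:1} and \ref{thm:2} concern the Feynman series themselves, and produce a strictly coassociative coproduct.

The new ingredient is theorem \ref{thm:int}. Its proof extends Khovanskii's proof \cite{Kh} of Kontsevich's planar vanishing lemma \cite{K2}. Related vanishing theorems for heat kernel propagators are in \cite{BG,WW}. We also borrow several ideas. Reading relations off the anomaly of a line, and letting the coupling depend on its direction, come from \cite{CWY}. Varying the propagator is a standard technique \cite{Le}, and the flatness argument in section \ref{sec:general} is modelled on \cite{Sh}.

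\section{Quasi-Triangular Hopf Algebras}
The ground field $\Bbbk$ is $\R$ or $\C$. Algebras over $\Bbbk[[\hbar]]$ are unital and topologically free, and tensor products are completed. A quantisation of a Lie bialgebra $(\fa,\delta)$ is a Hopf algebra that reduces to $\cU(\fa)$ modulo $\hbar$, such that $(\Delta-\Delta^{op})/\hbar$ reduces to $\delta$ on $\fa$ \cite{Dr}. It suffices to construct a bialgebra, since an identity map that is convolution invertible modulo $\hbar$ is convolution invertible. A quasi-triangular structure is an element $R\equiv 1$ modulo $\hbar$ such that
\begin{gather}
(\Delta\otimes 1)R=R_{13}R_{23},\qquad (1\otimes\Delta)R=R_{13}R_{12},\label{eq:hex}\\
R\,\Delta(x)\,R^{-1}=\Delta^{op}(x).\label{eq:intertwine}
\end{gather}

\section{Chern-Simons Theory for a Manin Triple}
\subsection{The basic setup}
Let $\g=\fa\oplus\fa^*$ be a finite-dimensional Lie algebra with a non-degenerate invariant symmetric pairing, for which $\fa$ and $\fa^*$ are isotropic subalgebras. The gauge field lives on $\R^2\times[-1,1]$ and takes values in $\fa$ on the lower boundary and in $\fa^*$ on the upper one. We take the Feynman rules below as the definition of the theory.

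Choose dual bases $\xi_i$ of $\fa$ and $\zeta^i$ of $\fa^*$, and let $\{\tau_a\}$ be their union. Summing over repeated indices, put
$$r=\xi_i\otimes\zeta^i=r^{ab}\tau_a\otimes\tau_b,\qquad \kappa^{ab}=r^{ab}+r^{ba},\qquad f_{abc}=\langle[\tau_a,\tau_b],\tau_c\rangle.$$
The cobracket of $\g$ is $\delta(x)=[x\otimes1+1\otimes x,r]$. On $\fa$ it is dual to the bracket of $\fa^*$.

Let $c^a$ be the odd generators of $\wedge\g^*$ and $\partial_a$ the left derivatives. The interaction vertex is $S=-\frac16f_{abc}c^ac^bc^c$, and the Jacobi identity reads
\begin{equation}\label{eq:jacobi}
\kappa^{ab}\,\partial_aS\,\partial_bS=0.
\end{equation}
Call $c^a$ \emph{outgoing} if $\tau_a\in\fa$ and \emph{incoming} if $\tau_a\in\fa^*$. Since $\fa$ and $\fa^*$ are isotropic subalgebras, every monomial of $S$ contains variables of both kinds.

\subsection{The propagator}
Write points of $\R^3$ as $(w,z)\in\C\times\R$ and call $z$ the height. On $S^2$ we use the coordinates $\theta=\arg w$ and $u=z$. Fix a smooth function $G$ on $[-1,1]$ that vanishes on a neighbourhood of $[-1,0]$ and has $G(1)=1$. Set
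$$\omega=\frac1{2\pi}\,d\theta\wedge dG(u).$$
This is the general axially symmetric form of integral one supported in the open upper hemisphere. We also need the interpolating form
$$\widetilde\omega=\frac1{2\pi}\,d\theta\wedge d\big(G_s(u)\big),\qquad G_s(u)=(1-s)\frac{1+u}2+s\,G(u),$$
on $[0,1]\times S^2$, where $d$ acts on $s$ as well. It is closed. It is smooth because $\partial_sG_s$ vanishes at $u=\pm1$ and $(1-u^2)d\theta$ is smooth. At $s=0$ it is the round volume form of integral one, and at $s=1$ it is $\omega$.

\subsection{Wilson lines}
A Wilson line is a horizontal line $q\mapsto(w_0+qe^{i\varphi},z)$ together with a \emph{coupling}, which is a linear map $\rho:\g\to B$ to an algebra. We identify $\rho$ with $c^a\rho(\tau_a)$. The direction $\varphi$ is a real number, not reduced modulo $2\pi$. The classical coupling is the inclusion $\iota:\g\to U$. An arrangement of finitely many disjoint lines is \emph{admissible} if no two lines at different heights are parallel.

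\section{Perturbation Theory}
\subsection{Feynman graphs and the expectation value}
Let $V$ be an ordered set consisting of $n$ internal vertices and of $k_\alpha$ external vertices on the $\alpha$-th line. Put $k=\sum k_\alpha$ and $V!=n!\prod k_\alpha!$. Let $\Conf_V$ be the space of distinct positions $x_v$, with internal vertices in $\R^3$ and external vertices on their lines, in any order. We orient it by $\vol_V=\bigwedge_v\vol_v$, where $\vol_v$ is $d^3x_v$ or $dq_v$.

Let $\omega_{vv'}$ be the pull-back of $\omega$ by the direction of $x_{v'}-x_v$. Give each vertex a copy $c_v$ of the odd variables. Put $\Phi_v=S/\hbar$ if $v$ is internal, and $\Phi_v=\rho_\alpha$ if $v$ is on the $\alpha$-th line. Define the closed form
\begin{equation}\label{eq:Omega}
\Omega_V=\exp\Big(\hbar\sum_{v\ne v'}\omega_{vv'}\,r^{ab}\,\partial^{v'}_b\partial^v_a\Big)\prod_v\Phi_v(c_v)\,\Big|_{c_v=c}.
\end{equation}
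It takes values in $\wedge\g^*\otimes\bigotimes_\alpha B_\alpha$. The odd variables are multiplied in the order of $V$, and the elements of $B_\alpha$ in the order of increasing $q$. Both $\vol_v$ and $\Phi_v$ are odd, so integrals of $\Omega_V$ do not depend on the order of $V$.

Expanding the exponential gives a sum over directed graphs. An edge removes an outgoing variable at its tail and an incoming variable at its head. The variables that remain are the \emph{legs}. A graph with edge set $E$ and $\ell$ legs has
\begin{equation}\label{eq:count}
\text{form degree } 2|E|=3n+k-\ell,\qquad \hbar\text{-order } |E|-n=\tfrac12(n+k-\ell).
\end{equation}
The expectation value of an admissible arrangement $\mathcal L$ is
$$\langle\mathcal L\rangle=\sum_V\frac1{V!}\int_{\Conf_V}\Omega_V,$$
with one $V$ for each choice of $n$ and the $k_\alpha$. Only graphs without legs contribute, and there are finitely many at each order.

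\subsection{Contributing graphs}
\begin{lemma}\label{lm:support}
Consider a graph with non-zero Lie algebra factor, at a configuration where its form, built from $\omega$, is non-zero. The graph has no oriented cycles, and the following hold.
\begin{enumerate}
\item[(a)] If there are no legs, each component meets two lines of different heights and lies between the lowest and the highest line. Its horizontal diameter is at most $C|E|$, where $C$ depends only on $\omega$ and the range of heights.
\item[(b)] Suppose that all lines have the same height. Then each component has a leg. If all legs are outgoing, the external vertices carry only elements of $\rho(\fa)$. If all legs are incoming, they carry only elements of $\rho(\fa^*)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every edge points strictly upwards, and its horizontal length is at most a constant times its vertical length. Every internal vertex has an incoming and an outgoing half-edge. So the lowest and highest vertices of a component without legs are external. This gives (a) and the first claim of (b).

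If all legs are outgoing, we can descend along edges from any internal vertex to an external one. In (b) no vertex is then below the lines, so no edge ends on a line. The incoming case is symmetric.
\end{proof}

For an admissible arrangement, a component therefore stays within a bounded distance of the crossing of any two lines of different heights that it meets. This has two consequences. First, the integrands of $\langle\mathcal L\rangle$ have bounded support inside the slab, uniformly in compact families. Second, components at distant crossings are independent and have a fixed order along the lines, which gives the following.

\begin{lemma}\label{lm:far}
Fix the heights and directions of the lines and an integer $N$. If the crossings are far enough apart, then modulo $\hbar^N$ the value $\langle\mathcal L\rangle$ is the product of the expectation values of the crossing pairs, taken in their order along the lines.
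\end{lemma}

\section{Finiteness of the Integrals}\label{sec:finite}
We use the following version of the compactification of \cite{AS,BT}; see \cite{Ga,AMN}. Take a finite family of closed submanifolds of a manifold $M$. Assume that it is closed under non-empty intersection and is locally a family of proper linear subspaces. Blow up the members spherically, in order of increasing dimension. The result is a manifold with corners, proper over $M$, which maps smoothly to the blow-up along each single member. It has one open face of codimension one for each member $W$. This face consists of the normal rays to $W$ that are based outside all smaller members and tangent to no larger member.

We apply this to the diagonals $x_v=x_{v'}$ and their intersections. Moving lines are allowed, since near a cluster of vertices a Euclidean motion brings its line to rest. The forms $\Omega_V$ extend smoothly. By lemma \ref{lm:support} the integrands of $\langle\mathcal L\rangle$ have compact support, so the integrals converge.

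\subsection{Boundary strata for collisions}
A member is described by a partition of $V$ into clusters. If two clusters each have more than one vertex, rescaling one of them moves along the face and preserves all edge directions. Then the integrand has no top-degree part on that face. So we need only faces with a single cluster $K$ of size at least two.

Such a face is $C_K\times\Conf_{V/K}$, where $V/K$ has one vertex $v_0$ in place of $K$. Let $n$ and $k$ now count the vertices of $K$.
\begin{itemize}
\item If $k=0$, then $C_K$ is the space of configurations of $K$ modulo translations and scalings. It has dimension $3n-4$.
\item If $k\ge1$, then $C_K$ is the space of configurations modulo scalings and translations along the line. It has dimension $3n+k-2$.
\end{itemize}
With $\lambda$ the size of the cluster, we orient $C_K$ by
\begin{equation}\label{eq:or}
\vol_K=-d\lambda\wedge\Or(C_K)\wedge\vol_{v_0}
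\end{equation}
up to a positive factor. List $K$ first in $V$ and $v_0$ first in $V/K$. On the face, an edge inside $K$ depends only on the point of $C_K$, and any other edge sees $K$ as the point $v_0$. By the chain rule in \eqref{eq:Omega},
\begin{equation}\label{eq:face}
\Omega_V\ \text{ restricts to }\ \Omega_{V/K}\ \text{ with }\ \Phi_{v_0}=\Omega_K.
\end{equation}
The space $C_V$ is itself the complement of the diagonals in a sphere. The same blow-up makes it compact, with relevant faces $C_K\times C_{V/K}$ for $K\subsetneq V$.

\subsection{Boundary strata for merging lines}\label{sec:mergefaces}
Consider two lines with the same height and direction, at distance $\gamma$. We number the left one first. For $K$ with $k\ge1$, let $C^{(2)}_K$ be the space of configurations at $\gamma=1$ modulo translations along the lines. It has dimension $3n+k-1$, and we orient it by $\vol_K=\Or(C_K^{(2)})\wedge\vol_{v_0}$.

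Now treat $\gamma\ge0$ as a coordinate and add $\{\gamma=0\}$ to the family of submanifolds. A point of a face over $\gamma=0$ gives the positions of the clusters of a partition, and the relative positions within clusters in units of $\gamma$. If a cluster of size at least two has no vertex on the merging lines, rescaling it shows that the face does not contribute. The other faces are
\begin{equation}\label{eq:mergeface}
\prod_jC^{(2)}_{K_j}\times\Conf_{V'},
\end{equation}
where $V'$ has one external vertex on the merged line for each $K_j$, and $|K_j|=1$ is allowed. Formula \eqref{eq:face} holds for each $K_j$. The forms $\Omega_{K_j}$ have even degree, so only even-dimensional $C_{K_j}^{(2)}$ contribute. Hence the boundary orientation differs from the product orientation by a sign independent of the partition.

Finally, $C^{(2)}_V$ is also the space of pairs ($\gamma$, configuration) modulo translations and scalings. So the same construction compactifies it. Its faces over $\gamma=0$ are \eqref{eq:mergeface} with $C_{V'}$ in place of $\Conf_{V'}$.

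\section{Stokes' Theorem}
We consider two kinds of families with a parameter $s$. In the first, the lines move and the propagator is $\omega$. In the second, one line is held fixed and the propagator is $\widetilde\omega$. In both we write $\Omega_K=\Omega^0_K+ds\wedge\Omega^1_K$.

\begin{definition}\label{def:local}
For a line with coupling $\rho$, define
$$\cA_s(\rho)=\sum_K\frac1{K!}\int_{C_K}\Omega^0_K,\qquad \cH_s(\rho)=\sum_K\frac1{K!}\int_{C_K}\Omega^1_K,$$
summing over $k\ge1$ and $|K|\ge2$. For two parallel lines with couplings $\rho_1,\rho_2$ and propagator $\omega$, define
$$\rho_1*\rho_2=\sum_K\frac1{K!}\int_{C^{(2)}_K}\Omega_K,$$
summing over $k\ge1$.
\end{definition}

By \eqref{eq:count}, $\cA_s(\rho)$ has two legs, so it is a map $\wedge^2\g\to B$. The other two sums have one leg, so they are couplings. Moreover $\cH_s$ is divisible by $\hbar$, and $\rho_1*\rho_2\equiv\rho_1\otimes1+1\otimes\rho_2$ modulo $\hbar$. All three constructions commute with algebra maps.

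For a family of the first kind, axial symmetry shows that $\cA_s=\cA$ does not depend on the line. It also shows that $\cH_s=\dot\varphi\,\cH^{\rm rot}$, where $\cH^{\rm rot}$ does not depend on the line. We call $\cA$ the \emph{anomaly} and say that $\rho$ is \emph{anomaly-free} if $\cA(\rho)=0$.

For a graph sum $\mathcal F$ and $\eta\in\wedge\g^*\otimes B$, let $\nabla_\eta\mathcal F$ be the sum with one distinguished external vertex, listed first and carrying $\Phi=\eta$. If $\eta$ is a coupling, this is the derivative of $\mathcal F$ with respect to $\rho$ in the direction $\eta$.

In the next two proofs we discard all faces whose cluster consists of internal vertices. This is justified by \eqref{eq:face} and theorem \ref{thm:int}, whose proof does not depend on this section.

\begin{proposition}\label{prop:stokes}
For couplings independent of $s$, the following hold.
\begin{enumerate}
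\item[(a)] For a family of admissible arrangements with anomaly-free couplings,
$$\partial_s\langle\mathcal L_s\rangle=\sum_\alpha\dot\varphi_\alpha\nabla_{\cH^{\rm rot}(\rho_\alpha)}\langle\mathcal L_s\rangle,$$
where the $\alpha$-th term has its distinguished vertex on the $\alpha$-th line.
\item[(b)] For either kind of family, $\partial_s\cA_s=\nabla_{\cH_s}\cA_s-\nabla_{\cA_s}\cH_s$.
\item[(c)] $\nabla_\cA\cA=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Apply Stokes' theorem to the graphs without legs on the family over $[s_0,s_1]$, oriented by $ds\wedge\vol_V$. The two ends give $\langle\mathcal L_{s_1}\rangle-\langle\mathcal L_{s_0}\rangle$. At the face of a cluster $K$ on a line, the outward conormal is $-d\lambda$. By \eqref{eq:or} this face is oriented by $-ds\wedge\Or(C_K)\wedge\vol_{V/K}$.

The factor $ds$ of the integrand comes either from $\Omega_K$ or from the other edges. In the first case $\dim C_K$ is odd, and integration over $C_K$ inserts a term of $\cH_s$ at $v_0$. In the second case $\dim C_K$ is even, and it inserts a term of $\cA$. The number of subsets of the same type as $K$, divided by $V!$, is $1/\big(K!\,(V\setminus K)!\big)$. So the terms add up to insertions of the full sums $\cH_s(\rho_\alpha)$ and $\cA(\rho_\alpha)=0$. Differentiating in $s_1$ gives (a).

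(b) Repeat this on $[s_0,s_1]\times C_V$ with graphs that have two legs. Moving the differential of the total size past $d\lambda\wedge\Or(C_K)$ gives an extra sign $(-1)^{1+\dim C_K}$. It is $+1$ for insertions of $\cH_s$ and $-1$ for insertions of $\cA_s$.

(c) Use $C_V$ and graphs with three legs. All faces insert $\cA$, with the same sign.
\end{proof}

\begin{proposition}\label{prop:merge}
Suppose that all couplings are anomaly-free.
\begin{enumerate}
\item[(a)] The coupling $\rho_1*\rho_2$ is anomaly-free.
\item[(b)] Let two lines of an admissible arrangement have the same direction and be the only lines at their height. Replacing them by one line with coupling $\rho_1*\rho_2$ preserves the expectation value.
\item[(c)] The operation $*$ is associative, and the zero coupling to $\Bbbk[[\hbar]]$ is a unit for it.
\end{enumerate}
\end{proposition}
\begin{proof}
No line rotates here. So a collision on a line inserts its anomaly, and these faces add up to zero.

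For (a), apply Stokes' theorem on $C_V^{(2)}$ to graphs with two legs. Only the faces over $\gamma=0$ remain. Integration over the spaces $C^{(2)}_{K_j}$ and summation over partitions put $\rho_1*\rho_2$ at every external vertex of $V'$. Hence $\cA(\rho_1*\rho_2)=0$. For (b), argue in the same way with graphs without legs on the family over $0\le\gamma\le\gamma_0$.

For (c), take three parallel lines at one height with gaps $\gamma_1,\gamma_2\ge0$. Divide the space of gaps and configurations by translations and scalings, and apply Stokes' theorem to graphs with one leg. The faces over $\gamma_1=0<\gamma_2$ give $(\rho_1*\rho_2)*\rho_3$, and those over $\gamma_2=0<\gamma_1$ give $\rho_1*(\rho_2*\rho_3)$. Their signs are opposite, since they lie over the two ends of the range of $\gamma_1/(\gamma_1+\gamma_2)$.

On a face over $\gamma_1=\gamma_2=0$, only the edges inside the clusters $K_j$ depend on this ratio. Those edges must therefore have total degree $1+\sum_j(3n_j+k_j-1)$. By \eqref{eq:count} some cluster graph has no legs, and its form vanishes by lemma \ref{lm:support}(b). This proves associativity.

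If one coupling is zero, all external vertices lie on the other line. For $|K|\ge2$, scaling about a point of that line moves in $C_K^{(2)}$ and preserves all edge directions. So only $|K|=1$ contributes.
\end{proof}

\section{Vanishing Theorems}
\subsection{Internal collisions}
\begin{theorem}\label{thm:int}
Let $K$ consist of $n\ge2$ internal vertices and use the propagator $\widetilde\omega$. Then for every $s$,
$$\int_{C_K}\Omega_K^0=\int_{C_K}\Omega^1_K=0.$$
In particular $\int_{C_K}\Omega_K=0$ for the propagator $\omega$.
\end{theorem}

We first prove a lemma. Define $\Log:(\C^*)^m\to\R^m$ by $\Log(y)=(\log|y_j|)_j$.

\begin{lemma}\label{lm:log}
Let $X\subset(\C^*)^m$ be a closed complex submanifold with $\Log X\ne\R^m$. For any smooth form $\beta$ on $\R^m$,
$$\int_Xd\arg y_1\wedge\dots\wedge d\arg y_m\wedge\Log^*\beta=0,$$
provided that the integral converges absolutely.
\end{lemma}
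\begin{proof}
By dominated convergence we may assume that $\beta$ has compact support. By linearity we may assume that $\beta=b(t)\,dt_I$ for a subset $I\subset\{1,\dots,m\}$.

The complex structure $J$ has determinant one on each tangent space, so it fixes forms of top degree. It sends $d\arg y_j$ to $d\log|y_j|$ and $d\log|y_j|$ to $-d\arg y_j$. Hence the integrand equals
$$\pm\Log^*(b\,dt_1\wedge\dots\wedge dt_m)\wedge\bigwedge_{j\in I}d\arg y_j.$$

The map $\Log$ is proper on $X$, so the complement of $\Log X$ is open, and it is non-empty by assumption. Choose a compactly supported $m$-form $\nu$ in this complement with the same integral as $b\,dt_1\wedge\dots\wedge dt_m$. The difference of the two forms is $d\alpha$, with $\alpha$ compactly supported. Since $\Log^*\nu=0$ on $X$, the integrand is the differential of $\pm\Log^*\alpha\wedge\bigwedge_{j\in I}d\arg y_j$. This form has compact support in $X$, so the integral vanishes.
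\end{proof}

\begin{proof}[Proof of theorem \ref{thm:int}]
Fix a graph on $K$. If it is disconnected, translating one component in a generic direction moves in $C_K$ and preserves all edge directions. So both integrands vanish.

If the graph is a tree, its form has degree $2n-2$. This is at least $\dim C_K=3n-4$ only for $n=2$. In that case $C_K=S^2$, and the two orientations of the edge add up to a multiple of \eqref{eq:jacobi}.

It remains to treat a connected graph with a cycle, not necessarily oriented. A double edge counts as a cycle. Let $(w_j,z_j)$, $0\le j\le m$, be the edge vectors. We discard null sets, use the scaling to arrange $|w_0|=1$, and put $y_j=w_j/w_0$. Since the graph is connected, $w_0$ and the $y_j$ determine the horizontal positions up to translation. Thus
$$C_K\cong S^1\times X\times\R^{n-1}$$
up to null sets. The first factor records $\theta_0=\arg w_0$, and the last records the heights modulo translation. The set $X$ of possible $(y_1,\dots,y_m)$ is the intersection of $(\C^*)^m$ with a complex affine subspace.

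The cycle contains an edge $j\ne0$. On $X$, the value $|y_j|$ is at most the sum of the $|y_i|$ over the other edges of the cycle. Hence $\Log X\ne\R^m$.

Since $\arg w_j=\theta_0+\arg y_j$, the form of the graph is a constant times
$$d\theta_0\wedge\bigwedge_{j=1}^md\arg y_j\wedge\bigwedge_{j=0}^md\Big(G_s\big(z_j\big/\sqrt{z_j^2+|y_j|^2}\big)\Big).$$
The last product is a smooth form in $\Log y$, the heights and $s$. Both integrals converge absolutely by section \ref{sec:finite}, so we may integrate over $X$ first. For almost all heights lemma \ref{lm:log} applies and gives zero.
\end{proof}

\subsection{External collisions}
The next lemma collects the arguments of \cite{K1,BT} that do not use antipodal symmetry.

\begin{lemma}\label{lm:valence}
A graph with $|K|\ge3$ contributes zero to the sums of definition \ref{def:local} in each of the following cases:
\begin{enumerate}
\item[(i)] it is disconnected;
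\item[(ii)] some internal vertex has exactly one edge;
\item[(iii)] some internal vertex has exactly two edges, one incoming and one outgoing.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), translate one component along the line. In case (ii), slide the vertex along its edge. These motions preserve all edge directions. As $|K|\ge3$, they are not tangent to the orbits of translations and scalings. So the integrand vanishes.

In case (iii), let the vertex be at $y$ and its neighbours at $x$ and $x'$. The involution $y\mapsto x+x'-y$ exchanges the two edge vectors. It preserves the form and reverses the orientation, so the integral vanishes.
\end{proof}

\begin{lemma}\label{lm:classical}
Modulo $\hbar$ we have $\cA_s(\rho)(x,y)=[\rho(x),\rho(y)]-\rho([x,y])$. For the round propagator this holds exactly.
\end{lemma}
\begin{proof}
The terms of order zero have $|K|=2$. By \eqref{eq:or}, the point $q_1<q_2$ is positively oriented, so two external vertices give $c^ac^b\rho(\tau_a)\rho(\tau_b)$. For an external vertex followed by an internal one, $C_K$ is $S^2$ with its standard orientation. This gives
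$$\kappa^{ab}\rho(\tau_a)\,\partial_bS=-\tfrac12c^ac^b\rho([\tau_a,\tau_b]).$$
Writing $\cA_s=\frac12c^ac^b\cA_s(\tau_a,\tau_b)$ gives the formula.

For the round propagator, reversing an edge only changes the sign of its form. So case (iii) of lemma \ref{lm:valence} holds for any directions of the two edges. If $|K|\ge3$, a vertex that carries a leg then puts the graph in one of the three cases.
\end{proof}

\section{Angle Independence and the Yang-Baxter Equation}
For either kind of family, consider the equation
\begin{equation}\label{eq:flow}
\dot\rho_s=-\cH_s(\rho_s).
\end{equation}
Since $\cH_s$ is divisible by $\hbar$, iterated integration gives a unique solution with a prescribed value at any one time. The solution is a non-commutative power series in that value, so it commutes with algebra maps.

By proposition \ref{prop:stokes}(b), $a_s=\cA_s(\rho_s)$ satisfies $\dot a_s=-\nabla_{a_s}\cH_s$. This equation is linear in $a_s$, and its coefficients have order $|E|-n=(n+k-1)/2>0$ in $\hbar$. By induction on the order, if $a_s$ vanishes at one time then it vanishes at all times.

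\begin{definition}
Solve \eqref{eq:flow} for the family $\widetilde\omega$, starting from $\iota$ at $s=0$, and let $\rho^0$ be the value at $s=1$. Let $\rho^\varphi$ be the solution of $\partial_\varphi\rho^\varphi=-\cH^{\rm rot}(\rho^\varphi)$ with initial value $\rho^0$.
\end{definition}

\begin{proposition}\label{prop:universal}
Each $\rho^\varphi$ is anomaly-free and equals $\iota$ modulo $\hbar$. Every anomaly-free coupling $\g\to B$ is $\psi\circ\rho^0$ for a unique algebra map $\psi:U\to B$.
\end{proposition}
\begin{proof}
By lemma \ref{lm:classical}, the zeros of the anomaly of the round propagator are the Lie algebra maps $\g\to B$. These are the maps $\psi\circ\iota$. The flow carries them bijectively to the zeros of $\cA$, and sends $\psi\circ\iota$ to $\psi\circ\rho^0$. The rotation flow preserves the zeros of $\cA$. Both flows are trivial modulo $\hbar$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:1}]
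Give each line of a family the coupling $\rho^{\varphi_\alpha(s)}$. The variation of the couplings cancels the right-hand side of proposition \ref{prop:stokes}(a). So the expectation value is constant.

Define $R=\langle L\,L'\rangle$, where $L$ is below $L'$ and $0<\varphi-\varphi'<\pi$. Such pairs form a connected set, so $R$ does not depend on the pair. At order $\hbar$ there is a single edge from $L$ to $L'$. Its direction maps $L\times L'$ diffeomorphically onto the upper hemisphere, with the sign of $\sin(\varphi-\varphi')$. Hence $R=1+\hbar r+O(\hbar^2)$.

As in \cite{Aa2}, take lines $L_1,L_2,L_3$ of increasing heights with directions $3\pi/4$, $\pi/2$, $\pi/4$. Let $L_1$ and $L_3$ pass through $w=0$, and let $L_2$ pass through $w=t\in\R$. By lemma \ref{lm:far}, modulo $\hbar^N$ the expectation value is $R_{12}R_{13}R_{23}$ for $t\gg0$ and $R_{23}R_{13}R_{12}$ for $t\ll0$. It does not depend on $t$, and $N$ is arbitrary.
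\end{proof}

\begin{remark}\label{rmk:BF}
Suppose that $\fa^*$ is abelian, so that each internal vertex has one incoming half-edge. A graph in $\cH_s(\iota)$ with an outgoing leg vanishes by lemma \ref{lm:valence}. A connected graph with an incoming leg is a binary tree whose leaves carry the commuting elements $\zeta^i$. It has a vertex with two leaves, and so vanishes by the antisymmetry of $f$. Thus $\rho^\varphi=\iota$, and we recover the theorem of \cite{Aa2} for our propagators. The same antisymmetry removes all internal vertices from $R$, and the remaining graphs sum to $R=e^{\hbar r}$.
\end{remark}

\begin{remark}
In general $\rho^\varphi$ does depend on $\varphi$. At order $\hbar$, the only graph in $\cH^{\rm rot}$ has one internal vertex joined to two external ones. Over a full turn of the line, its edge directions cover the product of two hemispheres once. So for $x\in\fa$,
$$\rho^\varphi(x)=\rho^0(x)\pm\frac{\hbar\varphi}{4\pi}\,[\cdot,\cdot]\circ\delta(x)+O(\hbar^2).$$
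This correction is already non-zero for $\mathfrak{sl}_2$.
\end{remark}

\section{The Quantum Group}
\subsection{The coproduct}
We prove the first half of theorem \ref{thm:2}. By propositions \ref{prop:merge}(a) and \ref{prop:universal}, there are unique algebra maps $\Delta:U\to U\otimes U$ and $\epsilon:U\to\Bbbk[[\hbar]]$ with
$$\Delta\circ\rho^0=\rho^0*\rho^0,\qquad\epsilon\circ\rho^0=0.$$
By proposition \ref{prop:merge}(c) they make $U$ a bialgebra. Modulo $\hbar$ it is the standard one.

Take two parallel lines of direction $0$, and a line of direction $-\pi/2$ above them. The upper line crosses the left line first. By proposition \ref{prop:merge}(b), the expectation value is $(\Delta\otimes1)R$ for every gap. Letting the gap grow, lemma \ref{lm:far} identifies it with $R_{13}R_{23}$. A line of direction $\pi/2$ below the pair crosses the right line first, and gives $(1\otimes\Delta)R=R_{13}R_{12}$. This proves \eqref{eq:hex}.

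Together with the Yang-Baxter equation, these identities give
$$R_{12}\,(\Delta\otimes1)(R)\,R_{12}^{-1}=(\Delta^{op}\otimes1)R,\qquad R_{23}\,(1\otimes\Delta)(R)\,R_{23}^{-1}=(1\otimes\Delta^{op})R.$$
So \eqref{eq:intertwine} holds for all elements obtained by applying a linear functional to one factor of $(R-1)/\hbar$. Modulo $\hbar$ these span $\g$, so they generate $U$ topologically. Hence \eqref{eq:intertwine} holds on $U$. Its first-order term says that $(\Delta-\Delta^{op})/\hbar$ reduces to $\delta$. \qed

\medskip
Let $U_+$ and $U_-$ be the closed subalgebras generated by $\rho^0(\fa)$ and $\rho^0(\fa^*)$. By lemma \ref{lm:support}(b), the relations $\cA(\rho^0)(\xi_i,\xi_j)=0$ involve only $\rho^0(\fa)$. They allow us to reorder monomials, order by order in $\hbar$. By the PBW theorem the ordered monomials in the $\rho^0(\xi_i)$ therefore form a topological basis of $U_+$, and this basis extends to one of $U$. The same holds for $U_-$.

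In a crossing, edges only leave the lower line and only enter the upper one. Computing $R$ once with $\varphi=0$ and once with $\varphi'=0$, we find
\begin{equation}\label{eq:triangular}
R\in(U_+\otimes U)\cap(U\otimes U_-)=U_+\otimes U_-.
\end{equation}

\subsection{Simple Lie algebras}
We now prove the second half of theorem \ref{thm:2}. Let $\mathfrak s=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$ be a complex simple Lie algebra with a non-zero invariant form. Give $\g=\mathfrak s\oplus\mathfrak h$ the difference of the two forms, and put $h^\pm=(h,\pm h)$. The standard triple has $\fa=\mathfrak n_+\oplus\mathfrak h^+$ and $\fa^*=\mathfrak n_-\oplus\mathfrak h^-$. We write $\mathfrak c=\mathfrak h^+\oplus\mathfrak h^-$.

Let $h_i\in\mathfrak h$ be dual to the simple root $\alpha_i$, and choose simple root vectors $x_i^\pm$ with pairing $1$. The Cartan part of $r$ is $r_0=\frac12\sum_j o_j^+\otimes o_j^-$, for an orthonormal basis $o_j$ of $\mathfrak h$. Put
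$$g_i=e^{-\hbar h_i^+/2},\qquad g_i'=e^{\hbar h_i^-/2}.$$
The Drinfeld-Jimbo double $D$ is generated by the commuting primitive elements of $\mathfrak c$ and by elements $E_i,F_i$ of weights $\pm\alpha_i$. These satisfy the quantum Serre relations and
\begin{gather}
[E_i,F_j]=\delta_{ij}(g_i'-g_i)/\hbar,\label{eq:EF}\\
\Delta E_i=E_i\otimes1+g_i\otimes E_i,\qquad\Delta F_i=1\otimes F_i+F_i\otimes g_i'.\label{eq:DJ}
\end{gather}
Setting $h^+=h^-$ and rescaling $F_i$ gives the conventions of \cite{Ja} with $q=e^{-\hbar/2}$.

\paragraph{Step 1: the Cartan subalgebra.}
Every $h\in\mathfrak c$ is orthogonal to $[\fa,\fa]$ and $[\fa^*,\fa^*]$. So a graph with $|K|\ge3$ whose only leg is labelled by $h$ falls under case (i) or (iii) of lemma \ref{lm:valence}. Hence $\rho^\varphi(h)=h$, and $h$ is primitive.

Since $r$ and $S$ are $\mathfrak c$-invariant, $\rho^\varphi$ preserves weights and $R$ has total weight zero. Let $R_0$ be the part of $R$ of weight zero in each factor. In a graph contributing to $R_0$, all labels on the lower line lie in $\mathfrak h^+$. The lowest internal vertex would then have a zero structure constant, so there is none. The remaining graphs have commuting labels and sum to $R_0=e^{\hbar r_0}$.

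\paragraph{Step 2: the generators.}
Let $\chi_i$ be the character of $U_-$ that vanishes on non-zero weights and has $\chi_i(h^-)=-\alpha_i(h)$. Let $p_i$ be the functional on $U_-$ supported in weight $-\alpha_i$ with $p_i(\rho^0(x_i^-)y)=\epsilon(y)$ for $y$ of weight zero. Then
$$p_i(xy)=p_i(x)\epsilon(y)+\chi_i(x)p_i(y).$$
Using \eqref{eq:triangular}, define $E_i=\hbar^{-1}(1\otimes p_i)R$. It reduces to $x_i^+$ modulo $\hbar$. Since $(1\otimes\chi_i)R=(1\otimes\chi_i)R_0=g_i$, the first identity in \eqref{eq:hex} gives the formula for $\Delta E_i$ in \eqref{eq:DJ}.

Define $p_i'$ on $U_+$ in the same way from $x_i^+$, and put $F_i=\hbar^{-1}(p_i'\otimes1)R$. The second identity in \eqref{eq:hex} gives the formula for $\Delta F_i$.

\paragraph{Step 3: the relations.}
Call $y$ skew-primitive if $\Delta y=y\otimes g'+g\otimes y$ for group-like $g,g'\equiv1$. If $y\ne0$, its leading coefficient in $\hbar$ is primitive in $\cU(\g)$, and so lies in $\g$. The quantum Serre expressions are skew-primitive, as a consequence of \eqref{eq:DJ} and the weight relations \cite[Lemma 4.10]{Ja}. A direct expansion gives
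$$\Delta[E_i,F_j]=[E_i,F_j]\otimes g_j'+g_i\otimes[E_i,F_j].$$
The weights of the Serre expressions, and of $[E_i,F_j]$ for $i\ne j$, do not occur in $\g$. So these elements vanish.

Now let $y$ have weight zero and satisfy $\Delta y=y\otimes g_i'+g_i\otimes y$. Its leading coefficient $y_0$ lies in $\mathfrak c$, and
$$0=\delta(y_0)=y_0\otimes h_i-h_i\otimes y_0.$$
Thus $y_0\in\C h_i$. The element $(g_i'-g_i)/\hbar$ satisfies the same conditions and has leading coefficient $h_i$. Subtracting multiples of it repeatedly shows that $y$ is a $\C[[\hbar]]$-multiple of it. For $y=[E_i,F_i]$ the factor is $1$ modulo $\hbar$. So \eqref{eq:EF} holds after rescaling $F_i$.

We obtain a Hopf algebra map $D\to U$. By Serre's theorem it is an isomorphism modulo $\hbar$, and hence it is an isomorphism.

\paragraph{Step 4: the $R$-matrix.}
The universal $R$-matrix of the double is a quasi-triangular structure in $U_+\otimes U_-$ \cite{Dr}. Suppose that it differs from $R$, and let $y$ be the leading coefficient of the difference. By \eqref{eq:hex} and \eqref{eq:triangular}, $y\in\fa\otimes\fa^*$. By \eqref{eq:intertwine}, $y$ is $\g$-invariant. So $y$ is a multiple of the Casimir tensor of $\mathfrak s$ plus a tensor of central elements. The multiple is zero, because $y$ has no component in $\mathfrak n_-\otimes\mathfrak n_+$. The central part is zero, because $\fa$ meets the centre trivially. Hence $y=0$, a contradiction. This completes the proof of theorem \ref{thm:2}. \qed

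\subsection{Lie bialgebras of any dimension}\label{sec:general}
\begin{proof}[Proof of theorem \ref{thm:3}]
Let $\fa$ be any Lie bialgebra, and define $S$ from the structure constants of its bracket and cobracket. We keep only graphs without oriented cycles, in which all legs and all half-edges at external vertices are outgoing. By lemma \ref{lm:support}, every other graph with outgoing legs has zero form.

Read from top to bottom, such a graph is a composite of brackets and cobrackets. Its legs are the inputs and its external vertices are the outputs. So all index sums are finite, and $\cA(\rho)$ and $\rho_1*\rho_2$ are defined for linear maps $\fa\to B$. They are natural in $\fa$.

This class of graphs is closed under the insertions in \eqref{eq:face}. Stokes' theorem and the vanishing arguments apply graph by graph, and their only algebraic input is \eqref{eq:jacobi}. The components of that equation are the Jacobi, co-Jacobi and cocycle identities. Hence propositions \ref{prop:stokes}(c) and \ref{prop:merge}(a),(c) remain true.

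Let $T$ be the tensor algebra of $\fa$ and $\rho:\fa\to T[[\hbar]]$ the inclusion. Put $M=(T\otimes\wedge^2\fa\otimes T)[[\hbar]]$, and let $\partial:M\to T[[\hbar]]$ be the bimodule map with $\partial(x\wedge y)=\cA(\rho)(x,y)$. Define
$$\cU_\hbar(\fa)=T[[\hbar]]/\partial M.$$
By lemma \ref{lm:classical} it reduces to $\cU(\fa)$ modulo $\hbar$. We show that it is topologically free.

Let $\partial_0$ be the reduction of $\partial$. The cobar construction of the Chevalley-Eilenberg coalgebra is a resolution of $\cU(\fa)$ \cite[\S3.6]{LV}. Exactness in degree one says that $\ker\partial_0$ is generated as a bimodule by the elements
$$\partial_0(m)\,m'-m\,\partial_0(m')\qquad\text{and}\qquad\sum_{\rm cyclic}\big(x\,(y\wedge z)-(y\wedge z)\,x+x\wedge[y,z]\big).$$
Elements of the first kind lift to $\ker\partial$ on replacing $\partial_0$ by $\partial$.

For the second kind, let $\eta=\frac12c^ic^j\,\xi_i\wedge\xi_j$. The element $(\nabla_\eta\cA)(x,y,z)$ of $M$ lies in $\ker\partial$ by proposition \ref{prop:stokes}(c). The computation in lemma \ref{lm:classical}, with $\eta$ at the first vertex, gives
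$$\nabla_\eta\cA\equiv\tfrac12c^ic^jc^k\big((\xi_i\wedge\xi_j)\,\xi_k-\xi_k\,(\xi_i\wedge\xi_j)+[\xi_i,\xi_j]\wedge\xi_k\big)\pmod\hbar.$$
Up to sign this is the second kind of generator.

So all of $\ker\partial_0$ lifts to $\ker\partial$. If $\hbar$ divides $\partial m$, we can therefore subtract an element of $\ker\partial$ to make $m$ divisible by $\hbar$. Thus $\partial M\cap\hbar T[[\hbar]]=\hbar\,\partial M$. It follows that the quotient is torsion-free and, as $M$ is complete, that $\partial M$ is closed. Hence $\cU_\hbar(\fa)$ is topologically free.

The induced coupling $\bar\rho:\fa\to\cU_\hbar(\fa)$ is anomaly-free by construction. By proposition \ref{prop:merge}, the formula $\Delta\circ\bar\rho=\bar\rho*\bar\rho$ defines a bialgebra structure. At order $\hbar$ the only graph has one internal vertex joined to both lines, so
$$\Delta x=x\otimes1+1\otimes x+\mu\hbar\,\delta(x)+O(\hbar^2).$$
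The weight $\mu$ does not depend on $\fa$. Theorem \ref{thm:2}, applied to one finite-dimensional example with $\delta\ne0$, gives $\mu=\frac12$. So $\cU_\hbar(\fa)$ quantises $\fa$. Functoriality follows from the naturality of $\cA$ and $*$.
\end{proof}

\section{Conclusion}
Axial symmetry of the propagator is enough to remove all bulk collision faces. The faces on the Wilson lines then supply the relations of the quantum group, while merging and crossing supply its coproduct and $R$-matrix. The bulk vertex needs no correction. The coupling to the lines is corrected by \eqref{eq:flow}, and we make no claim about the uncorrected coupling when $\fa^*$ is non-abelian. It remains open to evaluate the individual weights, and to decide which associator, if any, gives an Etingof-Kazhdan functor isomorphic to that of theorem \ref{thm:3}.

\begin{thebibliography}{99}
\bibitem{Aa1} N. H. Aamand, Chern-Simons theory and the $R$-matrix, Lett. Math. Phys. 111 (2021), 146.
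\bibitem{Aa2} N. H. Aamand, The $R$-matrix in 3d topological BF theory, arXiv:2309.15833.
\bibitem{AK} N. Aamand and D. Kaufman, A Wilson line realisation of quantum groups, arXiv:2307.10830.
\bibitem{AMN} B. Ammann, J. Mougel and V. Nistor, A comparison of the Georgescu and Vasy spaces associated to the $N$-body problems and applications, Ann. Henri Poincar\'e 23 (2022).
\bibitem{AS} S. Axelrod and I. M. Singer, Chern-Simons perturbation theory II, J. Differential Geom. 39 (1994), 173--213.
\bibitem{BG} P.-H. Balduf and D. Gaiotto, Combinatorial proof of a non-renormalization theorem, arXiv:2408.03192.
\bibitem{BT} R. Bott and C. Taubes, On the self-linking of knots, J. Math. Phys. 35 (1994), 5247--5287.
\bibitem{CFG} K. Costello, J. Francis and O. Gwilliam, Chern-Simons factorization algebras and knot polynomials, arXiv:2602.12412.
\bibitem{CWY} K. Costello, E. Witten and M. Yamazaki, Gauge theory and integrability I, II, ICCM Not. 6 (2018), 46--119 and 120--146.
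\bibitem{DN} T. Dimofte and W. Niu, Tannakian QFT: from spark algebras to quantum groups, arXiv:2411.04194.
\bibitem{Dr} V. G. Drinfeld, Quantum groups, Proc. ICM Berkeley 1986, 798--820.
\bibitem{EK} P. Etingof and D. Kazhdan, Quantization of Lie bialgebras I, Selecta Math. 2 (1996), 1--41.
\bibitem{Ga} G. Gaiffi, Models for real subspace arrangements and stratified manifolds, Int. Math. Res. Not. (2003).
\bibitem{Ja} J. C. Jantzen, Lectures on Quantum Groups, AMS, 1996.
\bibitem{Kh} A. G. Khovanskii, On a lemma of Kontsevich, Funct. Anal. Appl. 31 (1997), 296--298.
\bibitem{K1} M. Kontsevich, Feynman diagrams and low-dimensional topology, First European Congress of Mathematics, Vol. II (1994), 97--121.
\bibitem{K2} M. Kontsevich, Deformation quantization of Poisson manifolds, Lett. Math. Phys. 66 (2003), 157--216.
\bibitem{Le} C. Lescop, Invariants of links and 3-manifolds from graph configurations, arXiv:2001.09929.
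\bibitem{LV} J.-L. Loday and B. Vallette, Algebraic Operads, Springer, 2012.
\bibitem{MW} S. Merkulov and T. Willwacher, An explicit two step quantization of Poisson structures and Lie bialgebras, arXiv:1612.00368.
\bibitem{Sh} B. Shoikhet, Kontsevich formality and PBW algebras, arXiv:0708.1634.
\bibitem{WW} M. Wang and B. R. Williams, On the renormalization and quantization of topological-holomorphic field theories, arXiv:2407.08667.
\bibitem{Ze} K. Zeng, Factorization algebras and quantum groups from generalized Poisson sigma models, arXiv:2607.09486.
\end{thebibliography}
\end{document}
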